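\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[De Giorgi's theorem]{De Giorgi's theorem without a doubling measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We show that the doubling condition for the measure is not needed in De~Giorgi's regularity theorem. In a geometrically doubling metric space, such as $\R^n$, a Poincar\'e inequality and the lower bound $\mu(B(x,r))\ge br^s$ imply that $p$-harmonic functions and quasiminimizers are locally H\"older continuous. Scale invariant Sobolev and Harnack inequalities are not available in this setting. We replace them by a decay estimate for a product of integrals with many different exponents. It also gives a Liouville theorem, and H\"older exponents independent of the contrast for equations with monotone weights. Counterexamples show that geometric doubling cannot be omitted and that the lower bound cannot be replaced by any superpolynomial one.
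\end{abstract}

\maketitle

\section{Introduction}

By a metric measure space $(X,d,\mu)$ we mean a metric space with a Borel regular measure that is positive and finite on all open balls. The measure is doubling if $\mu(B(x,2r))\le C\mu(B(x,r))$ for all $x$ and $r$. Locally, a much weaker requirement is the lower bound
\begin{equation}
\label{low}
\mu(B(x,r))\ge br^s.
\end{equation}

Haj\l{}asz \cite{H1,H2} discovered that \eqref{low} is enough for the embedding theorems in his spaces $M^{1,p}$: it gives the Sobolev inequality when $p<s$ and H\"older continuity when $p>s$. The picture was recently completed by Alvarado, Dughayshim and Haj\l{}asz \cite{ADH}, who derived the Trudinger inequality for $p=s>1$ from \eqref{low} alone. They also observe that the other Sobolev spaces on metric spaces are usually studied under the doubling condition.

Those other spaces are the ones in which elliptic equations are posed. There the principal application of the embedding theorems is the theorem of De~Giorgi \cite{DG}, by which solutions are H\"older continuous even when $p\le s$. It was extended to weighted equations in $\R^n$ by Fabes, Kenig and Serapioni \cite{FKS} and by Heinonen, Kilpel\"ainen and Martio \cite{HKM}. Kinnunen and Shanmugalingam \cite{KS} proved it for quasiminimizers on metric spaces; see also \cite{BB}. All these results require a Poincar\'e inequality and a doubling measure. This leads to the question whether \eqref{low} can take the place of doubling in the regularity theory, as it does in the embedding theorems.

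The classical proofs do not adapt. They reduce the oscillation by a fixed factor at each scale, and for this they need a Sobolev inequality with the same constant on every ball. Such an inequality forces the measure to be doubling \cite{AH,KMR}. Mart\'in \cite{Mar} has recently shown that, for $p=1$ and measures of finite dimension, any gain of integrability beyond $L\log L$ already does so. Under \eqref{low}, the constants on a ball $B$ of radius $r$ depend on $\mu(B)/(br^s)$, which may grow like a negative power of $r$. The resulting reductions of the oscillation are too small even for continuity.

The positive results without doubling that we know of concern special geometries. Alkhutov and Zhikov \cite{AZ} treated two Muckenhoupt weights glued along a hyperplane. Korobenko, Rios, Sawyer and Shen \cite{KRSS} proved continuity for a class of infinitely degenerate operators. Petzoldt \cite{Pe} obtained regularity independent of the contrast for piecewise constant quasi-monotone coefficients in the plane.

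In this paper we answer the question. The answer is positive for every measure on $\R^n$, and more generally on every geometrically doubling space. It is negative in general.

A metric space is \emph{geometrically doubling} if there is $N$ such that every ball can be covered by $N$ balls of half the radius. This condition does not involve the measure. A Borel function $g\ge0$ is an upper gradient of $f$ if $|f(x)-f(y)|\le\int_\gamma g\,ds$ for all rectifiable curves $\gamma$ joining $x$ to $y$. We say that $X$ \emph{supports the Poincar\'e inequality with exponent} $q\ge1$ if there are $C_P>0$ and $\sigma\ge1$ such that
\begin{equation}
\label{PI}
\inf_{c\in\R}\int_B|f-c|^q\,d\mu\le (C_Pr)^q\int_{\sigma B}g^q\,d\mu
\end{equation}
whenever $B$ is a ball of radius $r$, $f$ is bounded and measurable on $\sigma B$, and $g$ is an upper gradient of $f$. This is the form used in \cite{Ra,SC}. It is implied by the version with integral averages on both sides.

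Let $1<p<\infty$ and let $\Omega\subset X$ be open. The Newtonian space $N^{1,p}(\Omega)$ consists of the functions $u\in L^p(\Omega)$ that have an upper gradient in $L^p(\Omega)$, and $g_u$ denotes the minimal $p$-weak upper gradient \cite{BB}. A function $u\in N^{1,p}(\Omega)$ is a \emph{$Q$-quasiminimizer} in $\Omega$ if
\[
\int_{\{\varphi\ne0\}}g_u^p\,d\mu\le Q\int_{\{\varphi\ne0\}}g_{u+\varphi}^p\,d\mu
\]
for all $\varphi\in N^{1,p}(X)$ that vanish outside $\Omega$. If $Q=1$, we call $u$ \emph{$p$-harmonic}. Continuity is not part of this definition.

Our main result is the following.

\begin{theorem}
\label{T1}
Let $1<p<\infty$ and $1\le q\le p$. Assume that $X$ is geometrically doubling and supports the Poincar\'e inequality with exponent $q$. Let $B_0=B(z,R)$, and assume that \eqref{low} holds for $x\in B_0$ and $0<r\le R$. Suppose that either
\begin{enumerate}
\item $u$ is $p$-harmonic in $B_0$, or
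\item $u$ is a $Q$-quasiminimizer in $B_0$ and $q<p$.
\end{enumerate}
Then $u$ has a representative that is locally H\"older continuous in $B_0$ with exponent $\alpha$. It satisfies
\begin{equation}
\label{sup}
\sup_{\frac12B_0}|u|\le C\left(\frac1{bR^s}\int_{B_0}|u|^p\,d\mu\right)^{1/p}
\end{equation}
and
\begin{equation}
\label{hol}
\osc_{B(z,r)}u\le C\left(\frac{\mu(B_0)}{bR^s}\cdot\frac rR\right)^{\alpha}\osc_{B_0}u,
\qquad 0<r\le R.
\end{equation}
The constants $\alpha>0$ and $C$ depend only on $s,p,q,Q,N,\sigma$ and $C_P$.
\end{theorem}

\begin{remark}
If $\mu$ is doubling, then $X$ is geometrically doubling and \eqref{low} holds with $bR^s$ comparable to $\mu(B_0)$. Moreover, \eqref{PI} is then equivalent to the usual $(1,q)$-Poincar\'e inequality \cite[Theorem~5.1]{SMP}. Thus Theorem~\ref{T1} contains the H\"older estimate of \cite{KS}. The assumption $q<p$ for quasiminimizers is also made there. We do not know whether it can be removed in our setting.
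\end{remark}

The proof rests on the next result, which makes no assumption at all on the growth of the measure.

\begin{theorem}
\label{T2}
Let $X$, $p$, $q$ and $u$ be as in Theorem~\ref{T1}, but do not assume \eqref{low}. Suppose that $u$ is essentially bounded in $B_0$. For every $\gamma>0$ there are exponents $\beta_1,\dots,\beta_M\ge2p$, depending only on $\gamma,p,q,Q,N,\sigma$ and $C_P$, with the following property. For every $t\in\R$, the function
\[
J(r)=\prod_{j=1}^M\left(\int_{B(z,r)}(u-t)_+^{\beta_j}\,d\mu\int_{B(z,r)}(u-t)_-^{\beta_j}\,d\mu\right)^{1/M}
\]
satisfies
\begin{equation}
\label{dec}
J(r)\le\left(\frac{2\sigma r}{R}\right)^{\gamma}J(R),\qquad 0<r\le R.
\end{equation}
\end{theorem}

The point is that $\gamma$ is arbitrary, so that the decay can be made to beat the power $r^s$ in \eqref{low}. The idea is as follows. Cover a ball by a bounded number of small cells. If the integral of $(u-t)_+^\beta$ does not grow very much from this ball to a larger one, then it is comparable to the contribution of a single cell. We show that one cell cannot play this role for two exponents of very different size. Hence, among sufficiently many exponents, most have fast growth. Which ones do may depend on the scale, and this is why we multiply them all.

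The product of the two phases is modelled on the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}. Combining the Caccioppoli inequality with Poincar\'e inequalities on a net of small balls is familiar from Kleiner's work \cite{Kl}. We also use De~Giorgi's slicing of level sets \cite{DG} and Moser's logarithmic estimate \cite{Mo}. The comparison of different exponents appears to be new.

At large scales, Theorem~\ref{T2} gives a Liouville theorem. Here polynomial growth around a single point is enough.

\begin{corollary}
\label{C1}
Let $X$, $p$, $q$ and $\alpha$ be as in Theorem~\ref{T1}, but instead of \eqref{low} assume that $\liminf_{R\to\infty}R^{-s}\mu(B(z,R))<\infty$. Suppose that $u$ satisfies {\rm(1)} or {\rm(2)} in every ball $B(z,R)$, with the same $Q$, and that $\esssup_{B(z,R)}|u|=o(R^\alpha)$ as $R\to\infty$. Then $u$ is constant almost everywhere.
\end{corollary}

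Our results are new already in $\R^n$. Let $w$ be locally integrable and positive almost everywhere, let $d\mu=w\,dx$, and consider the equation
\begin{equation}
\label{eqn}
\dv\mathcal A(x,\nabla u)=0,\qquad
\mathcal A(x,\xi)\cdot\xi\ge w(x)|\xi|^p,\qquad
|\mathcal A(x,\xi)|\le Qw(x)|\xi|^{p-1},
\end{equation}
where $\mathcal A$ is a Carath\'eodory function. As in \cite{HKM}, a weak solution in $B_0$ is a pair $(u,\nabla u)$ that satisfies the equation in the sense of distributions and is a limit in $L^p(B_0,\mu)$ of pairs $(f,\nabla f)$ with $f$ smooth.

\begin{corollary}
\label{C2}
Suppose that \eqref{PI} holds with $q=p$ for smooth $f$ and $g=|\nabla f|$, and that \eqref{low} holds for $x\in B_0$ and $0<r\le R$. Then the conclusions of Theorem~\ref{T1} hold for all weak solutions of \eqref{eqn} in $B_0$.

In particular, if $w$ is nondecreasing in each variable and $1\le w\le\Theta$, then every weak solution in the unit ball satisfies
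\[
\osc_{B(0,r)}u\le C(\Theta r)^\alpha\osc_{B(0,1)}u,\qquad 0<r\le1,
\]
where $C$ and $\alpha>0$ depend only on $n$, $p$ and $Q$.
\end{corollary}

\begin{remark}
An exponent independent of $\Theta$ cannot come from Harnack's inequality. Let $w=1$ for $x_n<0$ and $w=\Theta$ for $x_n\ge0$. The function equal to $r-\Theta x_n$ for $x_n<0$ and to $r-x_n$ for $x_n\ge0$ is a positive solution of $\dv(w\nabla u)=0$ in $B(0,r)$. It shows that the Harnack constant is at least $\Theta/2$ at every scale.
\end{remark}

Section~\ref{S5} contains further examples. They include Lebesgue measure plus the area measure of a hyperplane, and measures on $\R^n$ that are not doubling in any open set.

Theorem~\ref{T1} retains two consequences of the doubling condition, namely geometric doubling and \eqref{low}. Our last two results show that both are needed.

\begin{theorem}
\label{T3}
For every $1<p<\infty$ there is a compact geodesic metric measure space that satisfies \eqref{low} for some $s,b>0$ and all $0<r\le1/2$, supports the Poincar\'e inequality with every exponent $q\ge1$, and has a ball carrying a bounded $p$-harmonic function with no continuous representative.
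\end{theorem}

\begin{theorem}
\label{T4}
Let $V:(0,1]\to(0,1]$ satisfy $V(r)/r^s\to0$ as $r\to0$, for every $s$. Then there is a weight $w$ on $\R^2$ such that \eqref{PI} holds for every $q\ge1$ and $\mu(B(x,r))\ge cV(r)$ for all $x$ and $0<r\le1$, but $\dv(w\nabla u)=0$ has a bounded weak solution in the unit disc that is not H\"older continuous at the origin.
\end{theorem}

\subsection*{Notation}
The ball $\lambda B$ has the same center as $B$ and $\lambda$ times its radius. We write $a_+=\max\{a,0\}$ and $a_-=(-a)_+$. A number $m$ is a \emph{median} of $f$ on a set $D$ if each of the inequalities $f\ge m$ and $f\le m$ holds on at least half of $D$, in the sense of measure. We call $B(x,r)$ a \emph{subball} of $B(z,R)$ if $d(x,z)+r\le R$.

In Sections~\ref{S2}--\ref{S4} the space is geometrically doubling. The \emph{data} are $p,q,N,\sigma,C_P$ and the constant $H$ of Definition~\ref{D1}. The letter $C$ stands for constants that depend only on the data, and also on $s$ where \eqref{low} is used. They never depend on the exponent $\beta$.

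\section{Local boundedness}
\label{S2}

We begin by isolating the properties of $u$ that will be used.

\begin{definition}
\label{D1}
Let $u,g\in L^p(B_0)$ with $g\ge0$. We call $(u,g)$ a \emph{De~Giorgi pair} in $B_0$ if the following two conditions hold.

(a) Let $\phi$ be a bounded Lipschitz function on $\R$ that is $C^1$ outside a finite set, and put $\phi'=0$ on this set. If $B$ has radius $r$ and $\sigma B$ is a subball of $B_0$, then
\begin{equation}
\label{pa}
\inf_{c\in\R}\int_B|\phi(u)-c|^q\,d\mu\le(C_Pr)^q\int_{\sigma B}|\phi'(u)|^qg^q\,d\mu.
\end{equation}

(b) If $t\in\R$, $0<r<r'$, and $B(x,r')$ is a subball of $B_0$, then
\begin{equation}
\label{ca}
\int_{B(x,r)\cap\{u>t\}}g^p\,d\mu\le\frac{H}{(r'-r)^p}\int_{B(x,r')}(u-t)_+^p\,d\mu.
\end{equation}
When $q=p$ we require more generally that
\begin{equation}
\label{cb}
\int_{B(x,r)\cap\{u>t\}}\psi(u)g^p\,d\mu
\le\frac{H}{(r'-r)^p}\int_{B(x,r')\cap\{u>t\}}\frac{\Psi(u)^p}{\psi(u)^{p-1}}\,d\mu
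\end{equation}
for every bounded, continuous, nondecreasing $\psi:[t,\infty)\to(0,\infty)$, where $\Psi(\tau)=\int_t^\tau\psi$. The same inequalities are required for $-u$.
\end{definition}

The definition is preserved by restriction to subballs and by the substitution $(u,g)\mapsto(\lambda u+c,|\lambda|g)$, $\lambda\ne0$. The next lemma is standard; cf.\ \cite{BB,KS}. We recall the proof to make clear that it does not use doubling.

\begin{lemma}
\label{L1}
If $u$ is as in Theorem~\ref{T1} or~\ref{T2}, then $(u,g_u)$ is a De~Giorgi pair in $B_0$. If $u$ is as in Corollary~\ref{C2}, then so is $(u,|\nabla u|)$. In all cases $H$ depends only on $p$ and $Q$.
\end{lemma}

\begin{proof}
We use the calculus of weak upper gradients from \cite[Chapters~1 and~2]{BB}, which is valid in every metric measure space. The function $|\phi'(u)|g_u$ is a $p$-weak upper gradient of $\phi(u)$, so it is a limit in $L^p$ of upper gradients. Since $q\le p$, \eqref{pa} follows from \eqref{PI}. In the setting of Corollary~\ref{C2}, approximate $u$ by smooth functions, and approximate $\phi$ by smooth functions whose derivatives converge to $\phi'$ boundedly and pointwise.

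To prove (b), take a $2/(r'-r)$-Lipschitz function $0\le\zeta\le1$ that equals $1$ on $B(x,r)$ and vanishes outside $B(x,(r+r')/2)$. Put $\psi=\Psi=0$ on $(-\infty,t]$.

Let $u$ be $p$-harmonic and let $\varphi=-\eps\zeta^p\Psi(u)$, with $\eps>0$ small. Differentiation along curves gives
\[
g_{u+\varphi}\le\big(1-\eps\zeta^p\psi(u)\big)g_u+\eps p\zeta^{p-1}\Psi(u)g_\zeta.
\]
We compare the energies of $u$ and $u+\varphi$, divide by $\eps$, and let $\eps\to0$. The result is
\[
\int\zeta^p\psi(u)g_u^p\,d\mu\le p\int\zeta^{p-1}\Psi(u)g_\zeta\, g_u^{p-1}\,d\mu.
\]
H\"older's inequality yields \eqref{cb}, and $\psi\equiv1$ gives \eqref{ca}. For solutions of \eqref{eqn}, the test function $\zeta^p\Psi(u)$ gives the same inequality with $pQ$ in place of $p$.

Let $u$ be a $Q$-quasiminimizer, and denote the left hand side of \eqref{ca} by $E(r)$. With $\varphi=-\zeta(u-t)_+$ we have $g_{u+\varphi}\le(1-\zeta)g_u+(u-t)g_\zeta$ on $\{\varphi\ne0\}$. Hence
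\[
E(r)\le2^pQ\big(E(r')-E(r)\big)+\frac{4^pQ}{(r'-r)^p}\int_{B(x,r')}(u-t)_+^p\,d\mu.
\]
After adding $2^pQE(r)$ to both sides, we obtain \eqref{ca} from the iteration lemma \cite[Lemma~6.1]{Gi}. The same arguments apply to $-u$.
\end{proof}

The following estimate will be used twice. It is essential that its constant does not depend on $\beta$.

\begin{lemma}
\label{L2}
Let $(u,g)$ be a De~Giorgi pair in $B(z,r')$ and let $v=(u-t)_+$. Let $0<r<r'$ and $0<\rho\le(r'-r)/(2\sigma)$, and let $\{x_i\}$ be a maximal $\rho$-separated subset of $B(z,r)$. Choose measurable sets $D_i$ with
\[
B(x_i,\rho)\cap B(z,r)\subset D_i\subset B(x_i,\rho),
\]
and let $m_i$ be a median of $v$ on $D_i$. If $\beta=p$ or $\beta\ge2p$, then
\begin{equation}
\label{net}
\int_{B(z,r)}v^\beta\,d\mu\le C_0\sum_i\mu(D_i)m_i^\beta
+C_0\left(\frac{\rho}{r'-r}\right)^q\int_{B(z,r')}v^\beta\,d\mu,
\end{equation}
where $C_0$ depends only on the data.
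\end{lemma}

\begin{proof}
Put $U=B(z,(r+r')/2)\cap\{v>0\}$. We first show that
\begin{equation}
\label{pow}
\beta^p\int_Uv^{\beta-p}g^p\,d\mu\le\frac{C}{(r'-r)^p}\int_{B(z,r')}v^\beta\,d\mu.
\end{equation}
For $\beta=p$ this is \eqref{ca}. For $\beta\ge2p$, write \eqref{ca} at the level $t+\tau$, multiply it by $(\beta-p)\tau^{\beta-p-1}$, and integrate over $\tau>0$. On the left we get $\int_Uv^{\beta-p}g^p\,d\mu$. On the right, the substitution $\tau=ve^{-y}$ and the inequality $1-e^{-y}\le y$ give
\[
(\beta-p)\int_0^v\tau^{\beta-p-1}(v-\tau)^p\,d\tau
\le v^\beta(\beta-p)\int_0^\infty e^{-(\beta-p)y}y^p\,dy
=\frac{\Gamma(p+1)}{(\beta-p)^p}\,v^\beta.
\]
Since $\beta-p\ge\beta/2$, this proves \eqref{pow}.

By geometric doubling the set $\{x_i\}$ is finite. Fix $k\ge\max_im_i$ and let $f=\min\{v,k\}^{\beta/q}$. Then $m_i^{\beta/q}$ is a median of $f$ on $D_i$, so for every $c\in\R$ we have
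\[
\tfrac12\mu(D_i)\,|m_i^{\beta/q}-c|^q\le\int_{D_i}|f-c|^q\,d\mu.
\]
Together with \eqref{pa} on $B(x_i,\rho)$, this yields
\[
\int_{D_i}f^q\,d\mu\le C\mu(D_i)m_i^\beta+C\rho^q\beta^q\int_{U\cap B(x_i,\sigma\rho)}v^{\beta-q}g^q\,d\mu.
\]
The sets $D_i$ cover $B(z,r)$, and the overlap of the balls $B(x_i,\sigma\rho)$ is bounded in terms of $N$ and $\sigma$. We sum over $i$ and let $k\to\infty$. It remains to note that
\[
\beta^q\int_Uv^{\beta-q}g^q\,d\mu
\le\left(\beta^p\int_Uv^{\beta-p}g^p\,d\mu\right)^{q/p}\left(\int_Uv^\beta\,d\mu\right)^{1-q/p}
\]
by H\"older's inequality, and to apply \eqref{pow}.
\end{proof}

Local boundedness now follows from De~Giorgi's usual iteration.

\begin{lemma}
\label{L3}
Let $(u,g)$ be a De~Giorgi pair in $B_0=B(z,R)$, and let \eqref{low} hold for $x\in B_0$ and $0<r\le R$. If $v=(u-t)_+$ and $\beta\ge p$, then
\[
\esssup_{\frac12B_0}v\le C\left(\frac1{bR^s}\int_{B_0}v^\beta\,d\mu\right)^{1/\beta}.
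\]
\end{lemma}

\begin{proof}
First let $\beta=p$. For $\lambda>0$ and $k\ge0$ put
\[
R_k=\tfrac12(1+2^{-k})R,\qquad v_k=\big(v-(1-2^{-k})\lambda\big)_+,\qquad
y_k=\frac1{bR^s\lambda^p}\int_{B(z,R_k)}v_k^p\,d\mu.
\]
We claim that
\begin{equation}
\label{it}
y_{k+1}\le C\,2^{kq(1+p/s)}y_k^{1+q/s}.
\end{equation}
Since $y_{k+1}\le y_k$, we may assume that $y_k>0$. Let $\rho=R(2^{(k+1)p+1}y_k)^{1/s}$. Then \eqref{it} amounts to $y_{k+1}\le C(2^k\rho/R)^qy_k$, which is trivial if $\rho>2^{-k-3}R/\sigma$.

Otherwise we apply Lemma~\ref{L2} to $v_{k+1}$, with $r=R_{k+1}$, $r'=R_k$ and $D_i=B(x_i,\rho)$. By Chebyshev's inequality and \eqref{low},
\[
\mu\big(B(z,R_k)\cap\{v_{k+1}>0\}\big)\le2^{(k+1)p}bR^sy_k=\tfrac12b\rho^s\le\tfrac12\mu(D_i).
\]
Thus we can take $m_i=0$ for all $i$, and \eqref{net} gives the claim.

By \eqref{it}, there is $c>0$, depending only on $s$ and the data, such that $y_0\le c$ implies $y_k\to0$; see \cite[Lemma~7.1]{Gi}. In that case $v\le\lambda$ almost everywhere in $\frac12B_0$. This proves the lemma for $\beta=p$.

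For $\beta>p$, choose $\lambda$ with $\lambda^\beta=(bR^s)^{-1}\int_{B_0}v^\beta\,d\mu$. We may assume that $0<\lambda<\infty$. Since $(v-\lambda)_+^p\le\lambda^{p-\beta}v^\beta$, the first part, applied to $(v-\lambda)_+$, shows that $v-\lambda\le C\lambda$ almost everywhere in $\frac12B_0$.
\end{proof}

\section{The decay estimate}
\label{S3}

The main step concerns one phase and one scale.

\begin{proposition}
\label{P1}
For every $\Lambda>1$ there are exponents $\beta_1,\dots,\beta_M\ge2p$, depending only on $\Lambda$ and the data, with the following property. Let $B=B(z,r)$, let $(u,g)$ be a De~Giorgi pair in $2\sigma B$ with $u$ essentially bounded, and suppose that $v=(u-t)_+$ vanishes on at least half of $B$. Then
\begin{equation}
\label{fast}
\int_Bv^{\beta_j}\,d\mu\le\frac1\Lambda\int_{2\sigma B}v^{\beta_j}\,d\mu
\end{equation}
for at least $M/2$ of the indices $j$.
\end{proposition}

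\begin{proof}
Call an exponent $\beta\ge2p$ \emph{slow} if
\[
\int_{2\sigma B}v^\beta\,d\mu<\Lambda\int_Bv^\beta\,d\mu.
\]

\medskip
\noindent
{\sc Every slow exponent has a dominant cell.}
Fix $0<\eta\le1/(2\sigma)$ such that $C_0\eta^q\Lambda\le1/2$. Apply Lemma~\ref{L2} with $r'=2\sigma r$, $\rho=\eta r$ and $D_i=B(x_i,\rho)\cap B$. We call the sets $D_i$ cells. Their number is at most an integer $\kappa$ that depends only on $N$ and $\eta$. Neither the cells nor the medians $m_i$ depend on $\beta$.

If $\beta$ is slow, then the last term in \eqref{net} is at most half of the left hand side. Consequently, there is an index $i$ such that
\begin{equation}
\label{dom}
0<\int_{2\sigma B}v^\beta\,d\mu\le A\,\mu(D_i)\,m_i^\beta,\qquad\text{where }A=2C_0\kappa\Lambda.
\end{equation}
We say that such a cell $D_i$ is \emph{dominant} for $\beta$.

\medskip
\noindent
{\sc Two exponents with the same dominant cell.}
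Suppose that $D_i$ is dominant for both $\beta$ and $\beta'$, where $2p\le\beta<\beta'$. We will prove that
\begin{equation}
\label{gap}
\log_2(\beta'/\beta)\le L,
\end{equation}
with $L$ depending only on $A$ and the data.

By \eqref{dom}, $m_i>0$. Replacing $(u,g)$ by $((u-t)/m_i,\,g/m_i)$, we may assume that $v=u_+$ and $m_i=1$. Put $a=\mu(D_i)$. We have $(1-1/\beta)^\beta\ge1/4$, and Bernoulli's inequality gives $(v-1)_+\le(p/\beta')v^{\beta'/p}$. Therefore \eqref{dom}, used for $\beta$ and for $\beta'$ respectively, implies
\begin{equation}
\label{two}
\mu\Big(2\sigma B\cap\Big\{v>1-\frac1\beta\Big\}\Big)\le4Aa,
\qquad
\int_{2\sigma B}(v-1)_+^p\,d\mu\le\Big(\frac p{\beta'}\Big)^pAa.
\end{equation}

Let $\mathcal I$ be the set of integers $l$ with $\beta\le2^l\le\beta'$. For \eqref{gap} it suffices to bound the cardinality of $\mathcal I$. For $l\in\mathcal I$ put $\tau_l=1-2^{-l}$ and
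\[
S_l=\sigma B\cap\{\tau_l<v<\tau_{l+1}\},\qquad
f_l=\min\{2^{l+1}(v-\tau_l)_+,1\}.
\]
The sets $S_l$ are pairwise disjoint and contained in $\{v>1-1/\beta\}$.

The function $f_l$ equals $1$ on $D_i\cap\{v\ge1\}$, a subset of $B$ of measure at least $a/2$. It equals $0$ on $B\cap\{v=0\}$, whose measure is at least $\mu(B)/2\ge a/2$. Hence $\int_B|f_l-c|^q\,d\mu\ge2^{-q-1}a$ for every $c$, and \eqref{pa} gives
\begin{equation}
\label{lay}
a\le C(2^lr)^q\int_{S_l}g^q\,d\mu,\qquad l\in\mathcal I.
\end{equation}

\emph{The case $q<p$.} For $l\in\mathcal I$ we have
\[
(v-\tau_l)_+\le2^{-l}\chi_{\{v>1-1/\beta\}}+(v-1)_+
\qquad\text{and}\qquad 1/\beta'\le2^{-l}.
\]
Thus \eqref{ca}, applied to the balls $\sigma B\subset2\sigma B$, and \eqref{two} yield
\[
(2^lr)^p\int_{S_l}g^p\,d\mu\le C2^{lp}\int_{2\sigma B}(v-\tau_l)_+^p\,d\mu\le CAa.
\]
By \eqref{lay} and H\"older's inequality, $a\le C(Aa)^{q/p}\mu(S_l)^{1-q/p}$. This means that $\mu(S_l)\ge ca$, where $c>0$ depends only on $A$ and the data. The measures of the sets $S_l$ add up to at most $4Aa$ by \eqref{two}, so $\#\mathcal I\le4A/c$.

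\emph{The case $q=p$.} We use \eqref{cb} at the level $1-1/\beta$, with
\[
\psi(\tau)=\max\{1-\tau,1/\beta'\}^{-p}.
\]
Integration gives
\[
\Psi(\tau)\le\frac p{p-1}\max\{1-\tau,1/\beta'\}^{1-p}+(\beta')^p(\tau-1)_+,
\]
and hence
\[
\frac{\Psi(\tau)^p}{\psi(\tau)^{p-1}}\le C\big(1+(\beta')^p(\tau-1)_+^p\big).
\]
On $S_l$ we have $\psi(v)\ge2^{lp}$. Now \eqref{lay}, \eqref{cb} and \eqref{two} imply
\[
a\cdot\#\mathcal I\le Cr^p\sum_{l\in\mathcal I}2^{lp}\int_{S_l}g^p\,d\mu
\le Cr^p\int_{\sigma B\cap\{v>1-1/\beta\}}\psi(v)g^p\,d\mu\le CAa.
\]
This proves \eqref{gap} in both cases.

\medskip
\noindent
{\sc The choice of exponents.}
Let $M=2\kappa$ and $\beta_j=2p\cdot2^{(L+1)j}$ for $j=1,\dots,M$. By \eqref{gap}, a cell is dominant for at most one of these exponents. Hence at most $\kappa=M/2$ of them are slow, and all the others satisfy \eqref{fast}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
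We prove \eqref{dec} for every essentially bounded De~Giorgi pair, which suffices by Lemma~\ref{L1}. Take the exponents of Proposition~\ref{P1} with $\Lambda=(2\sigma)^{2\gamma}$.

Let $2\sigma r\le R$. One of the functions $(u-t)_+$ and $(u-t)_-$ vanishes on at least half of $B(z,r)$, and we apply the proposition to this function. When $2\sigma r$ is replaced by $r$, at least $M/2$ of the $2M$ integrals in the definition of $J$ decrease by the factor $\Lambda$, and none of them increases. Therefore
\[
J(r)\le\Lambda^{-1/2}J(2\sigma r)=(2\sigma)^{-\gamma}J(2\sigma r).
\]
For any $0<r\le R$, choose $k\ge0$ with $(2\sigma)^kr\le R<(2\sigma)^{k+1}r$. Then $k$ iterations and the monotonicity of $J$ give
\[
J(r)\le(2\sigma)^{-k\gamma}J(R)\le(2\sigma r/R)^\gamma J(R).\qedhere
\]
\end{proof}

\section{H\"older continuity}
\label{S4}

In this section we fix $\gamma=2s+2$, take the corresponding exponents $\beta_j$ from Theorem~\ref{T2}, and define $\alpha$ by
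\[
\frac1\alpha=\frac{\beta_1+\dots+\beta_M}{M}.
\]

\begin{proof}[Proof of Theorem~\ref{T1}]
Again the argument applies to every De~Giorgi pair. For the moment all suprema and oscillations are essential ones. Estimate \eqref{sup} is Lemma~\ref{L3} for $u$ and $-u$.

In the proof of \eqref{hol} we may assume that $\omega_0=\osc_{B_0}u$ is positive and finite. We may also assume that $r\le R/2$, because $\mu(B_0)\ge bR^s$. Let $\omega=\osc_{B(z,r)}u$, and let $t$ be the midpoint between the infimum and the supremum of $u$ on $B(z,r)$. Both $(u-t)_+$ and $(u-t)_-$ have supremum $\omega/2$ on $B(z,r)$. Lemma~\ref{L3} in $B(z,2r)$ therefore gives
\[
\int_{B(z,2r)}(u-t)_\pm^{\beta_j}\,d\mu\ge br^s(\omega/C)^{\beta_j},\qquad j=1,\dots,M.
\]
On the other hand, $|u-t|\le\omega_0$ almost everywhere in $B_0$. Thus \eqref{dec} yields
\[
br^s(\omega/C)^{1/\alpha}\le J(2r)^{1/2}
\le\Big(\frac{4\sigma r}R\Big)^{s+1}J(R)^{1/2}
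\le\Big(\frac{4\sigma r}R\Big)^{s+1}\mu(B_0)\,\omega_0^{1/\alpha}.
\]
This is \eqref{hol}.

Both estimates hold on every subball of $B_0$. It follows that, for every $x\in B_0$, the supremum and the infimum of $u$ on $B(x,r)$ have a common finite limit $u^*(x)$ as $r\to0$, and that $u^*$ is locally H\"older continuous with exponent $\alpha$. A geometrically doubling space is separable. Hence for every $\delta>0$ we can cover $B_0$ by countably many balls on which $|u-u^*|\le\delta$ almost everywhere. So $u^*$ is a representative of $u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Fix $t$ and $r$. For large $R$, \eqref{dec} gives
\[
J(r)^{1/2}\le\Big(\frac{2\sigma r}R\Big)^{s+1}\mu(B(z,R))\Big(|t|+\esssup_{B(z,R)}|u|\Big)^{1/\alpha}.
\]
The right hand side tends to zero along a sequence of radii $R\to\infty$, so $J(r)=0$. Thus either $u\le t$ almost everywhere in $B(z,r)$, or $u\ge t$ almost everywhere in $B(z,r)$. Since $t$ and $r$ are arbitrary, $u$ is constant.
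\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
The first assertion follows from Lemma~\ref{L1} and the proof of Theorem~\ref{T1}. If $1\le w\le\Theta$, then \eqref{low} holds with $s=n$ and $b=|B(0,1)|$, and $\mu(B(0,1))\le\Theta b$. If $w$ is also nondecreasing in each variable, then Example~\ref{E1} below gives \eqref{PI} with constants that depend only on $n$ and $p$.
\end{proof}

\section{Examples}
\label{S5}

\begin{example}
\label{E1}
Let $d\mu=w\,dx$ on $\R^n$. Suppose that $w$ is nondecreasing in each variable, or that $n\ge2$ and $w$ is a nondecreasing function of $|x|$. Then \eqref{PI} holds for every $q\ge1$, with constants independent of $w$. The proof moves mass along paths on which the weight increases, an idea used for quasi-monotone coefficients in \cite{PS}.

Given $B=B(x,r)$, we define maps $T_\tau y=y+\tau\xi(y)$, $0\le\tau\le1$, and a set $U$ as follows.
\begin{itemize}
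\item For monotone $w$, let $\xi=2r(1,\dots,1)$ and $U=T_1B$.
\item For radial $w$ and $|x|\ge r$, let $\xi=2rx/|x|$ and $U=T_1B$.
\item For radial $w$ and $|x|<r$, let $\xi(y)=2ry/|y|$ and $U=\{2r<|y|<4r\}$.
\end{itemize}
In each case $T_\tau$ is injective where it is defined, its Jacobian is at least $1$, and $w\circ T_\tau\ge w$ on $B$. Moreover $T_1B\subset U$ and $\inf_Uw\ge\sup_Bw$. The sets $T_\tau B$ and $U$ lie in $\sigma B$, with $\sigma$ depending only on $n$.

Integrating the upper gradient along the segments and changing variables, we get
\[
\int_B|f-f\circ T_1|^qw\,dy\le Cr^q\int_0^1\!\int_B(g^qw)\circ T_\tau\,dy\,d\tau\le Cr^q\int_{\sigma B}g^qw\,dy.
\]
If $c$ is the Lebesgue average of $f$ on $U$, the classical Poincar\'e inequality on $U$ gives
\[
\int_B|f\circ T_1-c|^qw\,dy\le\sup_Bw\int_U|f-c|^q\,dy\le Cr^q\int_Ug^qw\,dy.
\]
These two estimates prove \eqref{PI}.

In particular, our results apply near the origin to every nondecreasing radial weight that satisfies $w(x)\ge|x|^a$ there, for some $a>0$. The measure is not doubling if $w(2x)/w(x)$ is unbounded.
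\end{example}

\begin{example}
The generation of a dyadic rational $a$ is the least integer $k\ge0$ such that $2^ka\in\mathbb Z$. On $\R$ consider the measure
\[
\nu=dx+\sum_a\theta_a\delta_a,\qquad 0\le\theta_a\le4^{-k}\ \text{ if $a$ has generation $k$}.
\]
Let $\mu$ be a product of $n$ measures of this form. It satisfies \eqref{low} with $s=n$. We check that it satisfies \eqref{PI} for every $q\ge1$.

Let $I$ be a bounded interval and let $a\in I$ have the least generation. The set $I\setminus\{a\}$ contains at most $2^k|I|$ points of generation $k$, so $\nu(I\setminus\{a\})\le3|I|$. Hence
\[
\int_I|f-f(a)|^q\,d\nu\le3|I|\Big(\int_Ig\,dx\Big)^q\le3|I|^q\int_Ig^q\,d\nu.
\]
At the cost of a factor $2^q$ we can replace $f(a)$ by the $\nu$-average of $f$. On a cube, let $E_i$ be the average in the $i$th variable. These operators are contractions in $L^q(\mu)$, and
\[
f-E_1\cdots E_nf=\sum_{i=1}^nE_1\cdots E_{i-1}(f-E_if).
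\]
This gives the Poincar\'e inequality on cubes, and hence \eqref{PI} with $\sigma=\sqrt n$.

If a single factor has a single atom, then $\mu$ is Lebesgue measure plus a multiple of the area measure of a hyperplane. It models a thin, highly conducting layer. If all $\theta_a$ are positive, then $\mu$ has a dense set of atoms and is not doubling in any open set. Theorem~\ref{T1} applies in both cases.
\end{example}

\section{Counterexamples}

\begin{proof}[Proof of Theorem~\ref{T3}]
The space will be a metric graph with one point added. Fix $\eps>0$ so small that
\begin{equation}
\label{eps}
3\cdot2^p\,7^{p-1}\eps<(3/4)^{p-1}.
\end{equation}
In particular $2^p\eps<1/3$. The constants in this proof may depend on $\eps$.

\medskip
\noindent
{\sc The metric measure space.}
The vertices are the pairs of integers $(k,j)$ with $k\ge3$ and $|j|\le k$. If $k\ge4$, the \emph{parent} of $(k,j)$ is $(k-1,j)$ when $|j|<k$, and $(k-1,j-\sgn j)$ when $|j|=k$. There are two kinds of edges with the label $(k,j)$:
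\begin{itemize}
\item for $k\ge4$, a \emph{radial} edge of mass $\eps^{k+|j|}$ joins $(k,j)$ to its parent;
\item for $j\ne0$, a \emph{horizontal} edge of mass $\eps^{k+|j|+1}$ joins $(k,j)$ to $(k,j-\sgn j)$.
\end{itemize}
These edges have length $2^{-k}$, and we call $k$ their generation. The measure $\mu$ spreads the mass of each edge uniformly along it. The edges of generation $k$ have total mass at most $C\eps^k$.

Let $X$ be the completion of the graph in the path metric. Since $d((k,j),(k,0))\le k2^{-k}$, all sequences of points whose generations tend to infinity have the same limit $o$. Thus $X$ is the graph together with $o$, and it is compact and geodesic. We put $\mu(\{o\})=0$ and $|x|=d(x,o)$. The vertex $(k,j)$ has distance $2^{-k}$ from $o$, and on the edges of generation $k$ we have $2^{-k}\le|x|\le2^{1-k}$.

\medskip
\noindent
{\sc The lower bound.}
Define $s>1$ by $2^{-s}=\eps^2$. On an edge of generation $k$, the density of $\mu$ is at least $2^k\eps^{2k+1}=\eps2^{-k(s-1)}$. If $x$ lies on this edge and $r\le|x|/16$, then $r\le2^{-k-3}$, and $B(x,r)$ contains a segment of length $r$ of the edge. So $\mu(B(x,r))\ge\eps r^s$.

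Every ball $B(x,r)$ with $r\le1/2$ contains a ball $B(y,r/64)$ with $|y|\ge r/4$. Indeed, take $y=x$ if $|x|\ge r/4$, and any $y$ with $|y|=r/4$ otherwise. This proves \eqref{low}.

\medskip
\noindent
{\sc The Poincar\'e inequality.}
Let $B=B(x,r)$. If $r\le|x|/16$, then $B$ is a segment or a star with at most four legs, on which the densities are comparable. In this case \eqref{PI} follows from $|f-f(x)|\le\int_Bg\,ds$ on $B$ and H\"older's inequality.

Suppose that $r>|x|/16$, so that $B\subset B(o,17r)$. Let $n\ge3$ be the largest integer with $2^{-n}\ge17r$, or let $n=3$ if there is none. Let $Y$ consist of $o$, the horizontal edges of generation $n$, and all edges of higher generations. Then $2^{-n}<34r$ and $B\subset Y\subset84B$.

If $y\in Y$ lies on an edge with the label $(k,j)$, we join it to $(n,0)$ as follows. We go along that edge to $(k,j)$, then horizontally to $(k,0)$, and then radially to $(n,0)$. The points $y$ whose paths use a given edge $e$ form a set of measure at most $C\mu(e)$. Indeed, a horizontal edge with the label $(k,j)$ is used only from edges with labels $(k,j')$, $|j'|\ge|j|$. The radial edge with the label $(k,0)$ is used only from generations at least $k$. Any other radial edge is used only by its own points. Therefore, with $c=f(n,0)$,
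\[
\int_Y|f-c|\,d\mu\le C\sum_{e\subset Y}\mu(e)\int_eg\,ds\le C2^{-n}\int_Yg\,d\mu.
\]
This is \eqref{PI} for $q=1$. For $q>1$, apply the same estimate to $|f-c|^q$, with $q|f-c|^{q-1}g$ in place of $g$, and use H\"older's inequality.

\medskip
\noindent
{\sc Construction of $u$.}
For an edge $e=xy$ of generation $k$ put $c_e=2^{kp}\mu(e)$. If $f$ is affine on $e$, then $\int_e|f'|^p\,d\mu=c_e|f(x)-f(y)|^p$. Since $2^p\eps<1$, we have $\sum_ec_e<\infty$.

For $n\ge4$, consider the finite graph formed by the edges of generations $4,\dots,n$. Let $u_n$ minimize the sum of the terms $c_e|f(x)-f(y)|^p$ over this graph, subject to $f(3,j)=\sgn j$. The minimizer is unique. Hence it is odd in $j$, and in particular $u_n(k,0)=0$. By truncation, $|u_n|\le1$. At each vertex $x=(k,j)$ with $4\le k\le n$ we have $\Delta u_n(x)=0$, where
\[
\Delta f(x)=\sum_{e=xy}c_e\,|f(y)-f(x)|^{p-1}\sgn\big(f(y)-f(x)\big)
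\]
and the sum is over the edges of the finite graph.

We compare $1-u_n$ with the function
\[
\Phi(k,j)=\tfrac38+2^{-k}\big(8^{k-j}-3\big),\qquad 0\le j\le k.
\]
Let $x=(k,j)$ with $k\ge4$ and $j\ge1$, and put $D=2^{-k}8^{k-j}$. If $y$ is the parent of $x$, then
\[
\Phi(y)-\Phi(x)=
\begin{cases}
-\frac34D-3\cdot2^{-k}&\text{if }j<k,\\
-2D&\text{if }j=k.
\end{cases}
\]
The vertex $x$ has at most three other neighbors $y$. They are among $(k,j\pm1)$, $(k+1,j)$ and, if $j=k$, $(k+1,k+1)$. Each of them satisfies $\Phi(y)-\Phi(x)\le7D$, and the weight $c_e$ of the corresponding edge is at most $2^p\eps$ times that of the edge to the parent. Hence \eqref{eps} implies $\Delta\Phi(x)<0$.

We have $1-u_n\le\Phi$ when $j=0$, and also when $k=3$ and $j\ge1$. At any other vertex with $j\ge1$, a maximum of $1-u_n-\Phi$ would give $0=\Delta(1-u_n)\le\Delta\Phi<0$. So $1-u_n\le\Phi$ for all $j\ge0$, and in particular $u_n(k,k)\ge5/8$.

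A subsequence of $(u_n)$ converges at all vertices to a function $u$ with $|u|\le1$. It satisfies $\Delta u=0$ in the whole graph at all vertices with $k\ge4$, and
\begin{equation}
\label{disc}
u(k,0)=0,\qquad u(k,k)\ge5/8\qquad\text{for all }k.
\end{equation}
We extend $u$ affinely to the edges and put $u(o)=0$.

\medskip
\noindent
{\sc The function $u$ is $p$-harmonic and discontinuous.}
Let $\Omega=B(o,1/8)$. The function $1/|x|$ belongs to $L^p(\mu)$, and its integral over every nonconstant rectifiable curve through $o$ is infinite. Such curves therefore form a family of $p$-modulus zero. It follows that $u\in N^{1,p}(\Omega)$, and that $g_f=|f'|$ almost everywhere for all $f\in N^{1,p}(\Omega)$.

Let $\varphi\in N^{1,p}(X)$ vanish outside $\Omega$. In particular, it vanishes at the vertices with $k=3$. When comparing energies we may truncate $u+\varphi$ to $[-1,1]$, so we may assume that $\varphi$ is bounded. By convexity,
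\[
\int_\Omega|(u+\varphi)'|^p\,d\mu-\int_\Omega|u'|^p\,d\mu
\ge p\int_\Omega|u'|^{p-1}\sgn(u')\,\varphi'\,d\mu
=-p\sum_{k\ge4}\sum_j\varphi(k,j)\,\Delta u(k,j)=0.
\]
The summation by parts is justified because $\sum_ec_e<\infty$ and $u$ and $\varphi$ are bounded. Thus $u$ is $p$-harmonic in $\Omega$.

Finally, $u$ is continuous away from $o$. By \eqref{disc}, its essential oscillation is at least $5/8$ on every ball centered at $o$. So it has no continuous representative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
The construction is similar to that of bounded harmonic functions on rotationally symmetric manifolds \cite{March}. Let $h:[0,\infty)\to[1,\infty)$ be smooth and nondecreasing, with $h(t)\to\infty$. Put
\[
W(t)=\exp\Big(-\int_0^th\Big),\qquad w(x)=W\big(\log(1/|x|)\big)\quad\text{for }|x|\le1,
\]
and let $w=1$ outside the unit disc. Example~\ref{E1} gives \eqref{PI}. Every disc of radius $r\le1$ contains a disc of radius $r/4$ that does not meet $B(0,r/2)$. Hence
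\[
\mu(B(x,r))\ge cr^2W(\log(2/r))\ge cr^2(r/2)^{h(\log(2/r))}.
\]
Since $\log V(r)/\log r\to\infty$ as $r\to0$, this is at least a constant times $V(r)$ if $h$ grows slowly enough.

In the coordinates $t=\log(1/|x|)$ and $\theta=\arg x$, the function $u=f(t)\cos\theta$ solves $\dv(w\nabla u)=0$ in the punctured disc if $(Wf')'=Wf$, that is, if
\begin{equation}
\label{ode}
f''-hf'-f=0.
\end{equation}
The constant $1$ is a supersolution of \eqref{ode}. The function $F(t)=\exp(-\int_0^t1/h)$ is a subsolution, because $F''-hF'-F=(1+h')F/h^2>0$. We solve \eqref{ode} on $[0,T]$ with boundary values $1$, apply the maximum principle, and let $T\to\infty$ along a subsequence. This gives a solution on $[0,\infty)$ with $F\le f\le1$.

The function $Wf'$ has a finite limit at infinity, since $W$ is integrable. The limit is zero, since $f$ is bounded and $W\to0$. Hence $|f'(t)|\le W(t)^{-1}\int_t^\infty W\le1$, so $|\nabla u|\le2/|x|$. As $w\le|x|$, the energy of $u$ is finite, and a standard cutoff function at distance $\delta$ from the origin has energy $O(\delta)$. Therefore $u$ is a bounded weak solution in the whole disc. However, as $r\to0$,
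\[
\osc_{B(0,r)}u\ge2F\big(\log(1/r)\big)=r^{o(1)},
\]
because $h\to\infty$. Thus $u$ is not H\"older continuous at the origin.
\end{proof}

\end{document}
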